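\documentclass[11pt,a4paper]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hq}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gr}{\operatorname{Gr}}
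\newcommand{\GL}{\operatorname{GL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,d}

\begin{document}

\title{A solution to the local Banach isometric problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Banach's isometric conjecture, now a theorem, states that a Banach space
whose $n$-dimensional subspaces are all isometric, for one $n$ with
$2\le n<\dim X$, is a Hilbert space. We assume only that the subspaces in
an arbitrarily small connected open subset of the Grassmannian are
isometric. We prove that on their union the norm either comes from a
Hermitian form or is pulled back from an $n$-dimensional quotient. This
holds for every $n\geq2$, over the real, complex and quaternionic scalars,
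with no smoothness assumption. It was previously known for real spaces with
$n=2$ and $n=3$. The proof is by analytic continuation of the family of
subspace norms.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In 1932 Banach \cite[Remarks on Chapter~XII]{Banach} asked whether Hilbert
spaces are the only Banach spaces in which all proper subspaces of some
fixed finite dimension $n\geq2$ are isometric. We study the local form of
this question. Write $\Gr_n(X)$ for the Grassmannian of $n$-dimensional
linear subspaces of $X$.

\begin{problem}[Local Banach problem]\label{prob:local}
Let $X$ be a normed space, let $2\leq n<\dim X$, and suppose that the
members of a nonempty connected open set $\cU\subset\Gr_n(X)$ are mutually
isometric. What is the norm of $X$ on the union of these subspaces?
\end{problem}

There are two evident examples. The norm may be Euclidean on the union and
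different elsewhere. Alternatively, the unit ball may be a cylinder there:
if $E$ is any $n$-dimensional normed space, then every $n$-dimensional
subspace of $E\oplus_\infty Y$ close to $E$ is isometric to $E$.

Banach's own question is the case $\cU=\Gr_n(X)$. Auerbach, Mazur and
Ulam~\cite{AMU} answered it for real planes, and the theorems of
Dvoretzky~\cite{Dvoretzky} and Milman~\cite{Milman} cover
infinite-dimensional $X$. Gromov~\cite{Gromov} treated all even $n$, as well
as odd $n$ in sufficiently large codimension. Further odd dimensions are due
to Bor, Hern\'andez-Lamoneda, Jim\'enez-Desantiago and
Montejano~\cite{Bor}, to Bracho and Montejano~\cite{BM}, and to Ivanov,
Mamaev and Nordskova~\cite{IMN1}. In 2026 Lu and Yang~\cite{LY} finished the
real case; see also the earlier claim in~\cite{Zhang}. Their method was
carried over to complex spaces by Acuaviva and Kania~\cite{AK}, who also
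treat quaternionic spaces and star bodies, and by Dai, Deng, Shi, Wu and
Yang~\cite{Dai}.

Much less is known for general $\cU$, because a small open set carries none
of the topology on which most of these proofs depend. Ivanov~\cite{Ivanov}
solved Problem~\ref{prob:local} for $n=2$ and smooth strictly convex real
norms. Ivanov, Mamaev and Nordskova~\cite{IMN2} showed that for $n=2$ and
$n=3$ the two examples above are the only ones among finite-dimensional real
spaces. To our knowledge the problem has remained open for every $n\geq4$,
even or odd, and over the complex numbers for every $n$.

We solve it in all cases. Throughout, $\F$ denotes $\R$, $\C$ or the
quaternions $\Hq$.

\begin{theorem}\label{thm:main}
Let $X$ be a normed space over $\F$, let $n$ be an integer with
$2\leq n<\dim X$, and let $\cU\subset\Gr_n(X)$ be nonempty, connected and
open. The members of $\cU$ are mutually isometric if and only if at least
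one of the following holds.
\begin{enumerate}
\item[(i)] There is a bounded positive semidefinite Hermitian form $h$ on
$X$ such that $\|x\|^2=h(x,x)$ whenever $x\in H\in\cU$.
\item[(ii)] There is a closed subspace $Y\subset X$ of codimension $n$ such
that the quotient map sends every $H\in\cU$ isometrically onto $X/Y$.
\end{enumerate}
\end{theorem}

The isometries in the hypothesis are bijective, but need not be $\F$-linear.
If $\cU=\Gr_n(X)$, then (ii) is impossible, since some $H$ contains a
nonzero vector of $Y$. Thus Theorem~\ref{thm:main} contains the main theorem
of~\cite{LY}, together with its analogues for complex and quaternionic
normed spaces~\cite{AK,Dai}.

For real convex bodies, central symmetry is not needed. The cases $n=2,3$ of
the next statement are the result of~\cite{IMN2} mentioned above.

\begin{theorem}\label{thm:convex}
Let $K\subset\R^N$ be a convex body with $0\in\Int K$, let $2\leq n<N$, and
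let $\cU\subset\Gr_n(\R^N)$ be nonempty, connected and open. Suppose that
the sections $K\cap H$, $H\in\cU$, are linearly equivalent. Then there is a
set $K'$ with $K\cap H=K'\cap H$ for all $H\in\cU$, where either
$K'=\{Q\leq1\}$ for a positive semidefinite quadratic form $Q$, or
$K'=(K\cap H_0)+Y$ for some $H_0\in\cU$ and a complement $Y$ of $H_0$.
\end{theorem}

Mild assumptions on the norm exclude the cylinder.

\begin{corollary}\label{cor:strict}
Let $X$ be a normed space over $\F$, let $2\leq n<\dim X$, and suppose that
some nonempty open subset of $\Gr_n(X)$ consists of mutually isometric
subspaces. If $X$ is strictly convex, then these subspaces are Hilbert
spaces. If the norm is real-analytic on $X\setminus\{0\}$, then $X$ is an
inner product space.
\end{corollary}

All three statements come from a theorem about hyperplanes. By a
\emph{gauge} we mean a convex, positively homogeneous function that is
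positive away from the origin. When $\F\neq\R$ we also require invariance
under scalars of modulus one, so that a gauge is then a norm. Two gauges are
\emph{equivalent} if a real-linear isomorphism carries one to the other.

\begin{theorem}\label{thm:hyperplane}
Let $n\geq2$, let $\Phi$ be a gauge on an $(n+1)$-dimensional space $V$ over
$\F$, and let $E\subset V$ be a hyperplane. Suppose that $\Phi|_H$ is
equivalent to $p=\Phi|_E$ for every hyperplane $H$ close to $E$. Then either
$p^2$ is a real quadratic form, or there are $z\in V\setminus E$ and
$\eta>0$ such that
\begin{equation}\label{eq:cylinder}
\Phi(x+zt)=\Phi(x)\qquad\text{for all }x\in E\text{ and }t\in\F
\text{ with }|t|\leq\eta\,\Phi(x).
\end{equation}
\end{theorem}

As in \cite{Ivanov,IMN1,IMN2}, we begin by differentiating the family of
sections with respect to the hyperplane. Those papers analyze the resulting
first-order condition at a single hyperplane, and this analysis is what
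restricts them to $n\leq3$. We do not solve the first-order condition.
Instead we read it as a system of partial differential equations, and show
that a local solution which is not a cylinder continues analytically to all
hyperplanes.

More precisely, the hyperplanes near $E$ are the graphs of small functionals
$\lambda\in E^*$. The gauge of such a graph, pulled back to $E$, is a point
$u_\lambda$ of the finite-dimensional manifold of linear images of $p$. The
map $u$ solves an overdetermined system of finite type that is invariant
under dilations of $\lambda$. Hence $u$ is real-analytic, however irregular
$p$ may be, and a solution with small oscillation on a ball extends to a
much larger ball. Continuation can therefore stop only where $u_\lambda$
degenerates, and each degeneration produces a direction in which the gauge
is constant. At an extreme point of $\{p\leq1\}$, convexity of $\Phi$ leaves
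room for at most one such direction. It follows that either
\eqref{eq:cylinder} holds, or $\Phi$ agrees near $E$ with a gauge all of
whose hyperplane restrictions are equivalent. In the latter case the global
arguments of Gromov and of Lu and Yang apply. These arguments are thus an
ingredient of our proof; the new part is the passage from local to global.

Section~\ref{sec:prelim} contains the facts we need about convexity, moments
and elliptic systems. The analytic continuation is carried out in
Section~\ref{sec:continuation}, and the results stated above are deduced
from it in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Scalars act on vectors from the right. Subspaces and dimensions are taken
over $\F$ unless we call them real, whereas polynomials, derivatives and
integrals always refer to the underlying real spaces. Analytic means
real-analytic. For a normed space $X$, the topology of $\Gr_n(X)$ is the one
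for which the map from linearly independent $n$-tuples to their spans is
continuous and open.

Let $E$ be a space of dimension $n\geq2$. We fix a Hermitian inner product
on $E$, linear in the second variable, and write $|\cdot|$ for its norm and
for the dual norm. The space $E^*$ of $\F$-linear functionals is a left
vector space over $\F$, and $B(\lambda,r)$ denotes an open ball in it. We
shall often use that $\lambda(x)$ and $\lambda(y)$ can be prescribed
arbitrarily when $x,y\in E$ are linearly independent.

\subsection{Convex sets and gauges}

A set $U\subset E^*$ is \emph{balanced} if $tU\subset U$ for all $t\in\F$
with $|t|\leq1$. Every real-linear functional on $E^*$ has the form
$\lambda\mapsto\re\lambda(a)$ with $a\in E$. If $U$ is open and convex, an
\emph{outer normal} at $\lambda_*\in\partial U$ is a vector $a\in E$ such
that $\re\lambda(a)<\re\lambda_*(a)$ on $U$. The point $\lambda_*$ is
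\emph{smooth} if $a$ is unique up to a positive factor. A boundary point
lying on a closed ball contained in $\overline U$ is smooth. By taking
nearest boundary points to points of $U$, one sees that smooth points are
dense in $\partial U$.

\begin{lemma}\label{lem:flat}
Let $\Phi$ be a gauge on a vector space $X$, and let $x,z_1,\dots,z_l\in X$.
If $\Phi(x+z_it)=\Phi(x)$ for all $i$ and all $|t|\leq r$, then
$\Phi(x+\sum_iz_it_i)=\Phi(x)$ whenever $\max_i|t_i|\leq r/l$. Consequently,
\[
Z(x)=\{z\in X:\Phi(x+zt)=\Phi(x)\text{ for all sufficiently small }t\in\F\}
\]
is a subspace. Moreover, $\Phi(x+z)\geq\Phi(x)$ for every $z\in Z(x)$.
\end{lemma}

\begin{proof}
Put $y=\sum_iz_it_i$. The point $x\pm y$ is the average of the points
$x\pm lz_it_i$, so $\Phi(x\pm y)\leq\Phi(x)$. Since
$2\Phi(x)\leq\Phi(x+y)+\Phi(x-y)$, both inequalities are equalities. For the
last claim, a local minimum of the convex function $s\mapsto\Phi(x+sz)$ on
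$\R$ is a global minimum.
\end{proof}

\subsection{The orbit of a gauge and its moments}

Fix a gauge $p$ on $E$ and put
\[
\cN=\{p\circ g:g\in\GL_\R(E)\},\qquad G=\{g\in\GL_\R(E):p\circ g=p\}.
\]
The group $G$ is compact. We identify $\cN$ with $G\backslash\GL_\R(E)$, an
analytic manifold whose dimension we denote by $d\geq1$. The map
$g\mapsto p\circ g$ has local analytic sections, and $\GL_\R(E)$ acts
analytically on $\cN$ by composition.

\begin{lemma}\label{lem:limits}
If $q_j\in\cN$ converge pointwise to finite limits on a dense subset of $E$,
then they converge locally uniformly to $q=p\circ g$ for some
$g\in\End_\R(E)$. If $q$ is positive away from $0$, then $q\in\cN$ and
$q_j\to q$ in the manifold $\cN$.
\end{lemma}

\begin{proof}
Write $q_j=p\circ g_j$. The dense set contains a real basis and
$p\geq c|\cdot|$ for some $c>0$, so the sequence $(g_j)$ is bounded. For
every cluster point $g$, the continuous function $p\circ g$ equals
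$\lim q_j$ on the dense set, so it does not depend on $g$. If it is positive
away from $0$, then all cluster points are invertible and represent the same
point of $\cN$. Both assertions follow.
\end{proof}

Lu and Yang \cite[Section~3.1]{LY} use finitely many moments as coordinates
on the orbit of a convex body. We need a variant of this device that is
linear in the gauge. Let $\cT$ be the space of functions $P(x)e^{-|x|^2}$,
where $P$ is a real polynomial on $E$. For measurable $f$ of polynomial
growth,
\begin{equation}\label{eq:total}
\int_Ef\chi\dd x=0\ \text{ for all }\chi\in\cT
\quad\Longrightarrow\quad f=0\ \text{ almost everywhere}.
\end{equation}
Indeed, the Fourier transform of $fe^{-|x|^2}$ is then an entire function
with vanishing Taylor series. For $\chi\in\cT$ and $q\in\cN$, set
$M_\chi(q)=\int_Eq\chi\dd x$.

\begin{lemma}\label{lem:moments}
Each $M_\chi$ is analytic on $\cN$. For each $q\in\cN$ there is a linear map
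$\xi\mapsto\widehat\xi$ from $T_q\cN$ to the measurable functions of at most
linear growth on $E$ such that
\begin{equation}\label{eq:dM}
dM_\chi(\xi)=\int_E\widehat\xi\,\chi\dd x\qquad(\chi\in\cT),
\end{equation}
and $\widehat\xi$ vanishes almost everywhere only if $\xi=0$. In particular,
some $d$ of the functions $M_\chi$ form an analytic chart near $q$.
\end{lemma}

\begin{proof}
We have $M_\chi(p\circ g)=|\det g|^{-1}\int_Ep(y)\chi(g^{-1}y)\dd y$. The
integrand keeps uniform Gaussian decay under small complex perturbations of
the matrix $g^{-1}$, so the integral is holomorphic in its entries. This
proves analyticity.

Each $\xi\in T_q\cN$ is the velocity at $s=0$ of a curve $q\circ\exp(sA)$
with $A\in\End_\R(E)$. Put $\widehat\xi(x)=dq_x(Ax)$ where the Lipschitz
function $q$ is differentiable, and $\widehat\xi(x)=0$ on the remaining null
set. We choose $A$ linearly in $\xi$. Dominated convergence gives
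\eqref{eq:dM}. Suppose that $\widehat\xi=0$ almost everywhere. By Fubini's
theorem, for almost every $x$ the locally Lipschitz function
$s\mapsto q(\exp(sA)x)$ has derivative zero almost everywhere. Hence
$q\circ\exp(sA)=q$ for all $s$, and $\xi=0$. By \eqref{eq:total}, the
differentials $dM_\chi$ therefore span the cotangent space at $q$.
\end{proof}

\subsection{Elliptic systems}

We use the interior Schauder theorem for systems in the following form
\cite[Chapter~5]{GM}. Let $w\in W^{1,2}_{\mathrm{loc}}$ be a weak solution
of $\dv(\mathcal A\,Dw)=0$, where $\mathcal A$ satisfies the
Legendre--Hadamard condition
$\langle\mathcal A(\ell\otimes\xi),\ell\otimes\xi\rangle\geq
c|\ell|^2|\xi|^2$ with $c>0$. If $\mathcal A\in C^{j,\alpha}_{\mathrm{loc}}$
with $j\geq0$ and $0<\alpha<1$, then $w\in C^{j+1,\alpha}_{\mathrm{loc}}$.

\begin{lemma}\label{lem:elliptic}
For $y$ in an open set $W\subset\R^d$, let
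$\cL(y):\Hom_\R(E^*,\R^d)\to\R^l$ be a linear map that depends smoothly on
$y$ and has no element of rank one in its kernel. If a locally Lipschitz map
$w$ from an open subset of $E^*$ to $W$ satisfies $\cL(w)Dw=0$ almost
everywhere, then $w$ is smooth.
\end{lemma}

\begin{proof}
The map $w$ is a weak solution of $\dv(\mathcal A\,Dw)=0$ with
$\mathcal A=\cL(w)^*\cL(w)$, and the Legendre--Hadamard condition holds on
compact sets. If $w\in C^{j,1/2}_{\mathrm{loc}}$, then the same is true of
$\mathcal A$, and so $w\in C^{j+1,1/2}_{\mathrm{loc}}$. Induction from $j=0$
finishes the proof.
\end{proof}

\section{The family of section gauges and its globalization}
\label{sec:continuation}

Our goal in this section is Theorem~\ref{thm:global}, which extends a
non-cylindrical local family of equivalent sections to a global one. We
derive the differential equations of the family, determine what can stop the
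continuation of a solution, and then use convexity to control this
obstruction.

\subsection{A system of finite type}

\begin{definition}\label{def:coherent}
Let $U\subset E^*$ be open and convex. A continuous map $u:U\to\cN$,
$\lambda\mapsto u_\lambda$, is \emph{coherent} if every $u_\lambda$ is a
gauge and
\begin{equation}\label{eq:coherent}
u_\lambda(x)=u_\mu(x)\qquad\text{whenever }\lambda,\mu\in U,\ x\in E
\text{ and }\lambda(x)=\mu(x).
\end{equation}
\end{definition}

Condition \eqref{eq:coherent} says that the gauges, transferred to the
graphs of the functionals, agree where two graphs meet. Coherence is
preserved by the substitutions $\lambda\mapsto\lambda_0+s\lambda$ with
$s>0$.

Let $\Theta$ be the set of maps $\theta:E\to E^*$ whose real coordinates
belong to $\cT$ and which satisfy $\theta(x)(x)=0$ for all $x$. For
$\mu\in E^*$ put
\[
\mu_x=|x|^2\mu-\mu(x)\langle x,\cdot\,\rangle\in E^*.
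\]
Then $x\mapsto\chi(x)\mu_x$ belongs to $\Theta$ for every $\chi\in\cT$, and
$\mu_x=|x|^2\mu$ if $\mu(x)=0$. For $\theta\in\Theta$, the formula
$M_\theta(q)=\int_Eq\,\theta\dd x$ defines an analytic map
$M_\theta:\cN\to E^*$. Thus $M_\theta\circ u$ is a vector field on $U$.

\begin{lemma}\label{lem:divergence}
Let $U\subset E^*$ be open and convex. A continuous map $u:U\to\cN$
satisfies \eqref{eq:coherent} if and only if, in the sense of distributions,
\begin{equation}\label{eq:system}
\dv(M_\theta\circ u)=0\qquad\text{for all }\theta\in\Theta.
\end{equation}
If $u$ is analytic and is coherent on some ball in $U$, then it is coherent
on $U$.
\end{lemma}

\begin{proof}
For $\zeta\in C_c^\infty(U)$, let
$I_\zeta(x,\mu)=\int_Uu_\lambda(x)\,\partial_\mu\zeta(\lambda)\dd\lambda$.
This function is continuous, real-linear in $\mu$, and of at most linear
growth in $x$. Since $U$ is convex, \eqref{eq:coherent} holds exactly when
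$I_\zeta(x,\mu)=0$ for all $\zeta$ and all $(x,\mu)$ with $\mu(x)=0$. By
Fubini's theorem, \eqref{eq:system} holds exactly when
$\int_EI_\zeta(x,\theta(x))\dd x=0$ for all $\zeta$ and $\theta$. So
\eqref{eq:coherent} implies \eqref{eq:system}. Conversely, take
$\theta(x)=\chi(x)\mu_x$. Then \eqref{eq:total} and continuity give
$I_\zeta(x,\mu_x)=0$ for all $x$, and hence $I_\zeta(x,\mu)=0$ whenever
$\mu(x)=0$.

For analytic $u$, the equations \eqref{eq:system} propagate from a ball to
$U$ by the identity theorem. When $\F\neq\R$, so does the invariance of
$u_\lambda$ under a scalar $\omega$ of modulus one, because
$q\mapsto q(\,\cdot\,\omega)$ is an analytic self-map of $\cN$.
\end{proof}

From now on put $k=d+1\geq2$. The next lemma says that the linearization of
\eqref{eq:system} has finite type. Its proof uses the classical device of
removing ridge functions by directional derivatives.

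\begin{lemma}\label{lem:finite-type}
Let $q\in\cN$, and let $v:E^*\to T_q\cN$ be a homogeneous polynomial map of
degree $k$ such that $\dv\bigl((dM_\theta)_q\circ v\bigr)=0$ for all
$\theta\in\Theta$. Then $v=0$.
\end{lemma}

\begin{proof}
Put $f(\lambda,x)=\widehat{v(\lambda)}(x)$. By \eqref{eq:dM}, the hypothesis
reads $\int_E\partial_{\theta(x)}f(\lambda,x)\dd x=0$, where the derivative
is taken in $\lambda$. Choosing $\theta(x)=\chi(x)\mu_x$ and using
\eqref{eq:total}, we get $\partial_{\mu_x}f(\lambda,x)=0$ for almost every
$x$. This expression is a polynomial of bounded degree in $(\lambda,\mu)$,
so one set $E'\subset E\setminus\{0\}$ of full measure serves for all
$(\lambda,\mu)$. Therefore
\[
f(\lambda,x)=P_x(\lambda(x))\qquad(x\in E',\ \lambda\in E^*),
\]
where $P_x$ is a homogeneous real polynomial of degree $k$ on $\F$.

By Lemma~\ref{lem:moments}, the functionals $\xi\mapsto\widehat\xi(x)$,
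$x\in E'$, span the dual of $T_q\cN$. Let $x_1,\dots,x_d\in E'$ give a
basis. For each $x\in E'$ there are then real numbers $c_i$ with
\[
P_x(\lambda(x))=\sum_{i=1}^dc_iP_{x_i}(\lambda(x_i))
\qquad(\lambda\in E^*).
\]
Suppose that $x$ lies on none of the lines $x_i\F$. Given $t\in\F$, choose
$\mu_i\in E^*$ with $\mu_i(x_i)=0$ and $\mu_i(x)=t$. The operator
$\partial_{\mu_1}\cdots\partial_{\mu_d}$ annihilates the right-hand side.
Hence the $d$th derivative of $P_x$ in the direction $t$ vanishes
identically. Its value at the point $t$ is $k!\,P_x(t)$, so $P_x=0$. Since
$n\geq2$, the excluded lines are null sets. Thus $\widehat{v(\lambda)}=0$
almost everywhere, and $v(\lambda)=0$ for every $\lambda$.
\end{proof}

We now prolong the system, in the manner customary for equations of finite
type.

\begin{lemma}\label{lem:prolongation}
Every $q\in\cN$ has a neighborhood $O$ with an analytic chart
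$\psi=(M_{\chi_i}-M_{\chi_i}(q))_{i=1}^d$, an analytic map $F$ and a constant
$C$ with the following property. If $u:U\to O$ is coherent and
$w=\psi\circ u$ is locally Lipschitz, then $w$ is smooth and
\begin{equation}\label{eq:prolonged}
D^kw=F(w,Dw,\dots,D^{k-1}w).
\end{equation}
Here $F(y,w_1,\dots,w_{k-1})$ is defined for $y\in\psi(O)$ and arbitrary
symmetric $j$-linear maps $w_j$, and
\begin{equation}\label{eq:weight}
|F(y,w_1,\dots,w_{k-1})|\leq C\max_{1\leq j<k}|w_j|^{k/j}.
\end{equation}
\end{lemma}

\begin{proof}
Take the chart from Lemma~\ref{lem:moments}. For $T\in\Hom_\R(E^*,\R^d)$,
set
\[
\cL_\theta(y)T=\tr\bigl(D(M_\theta\circ\psi^{-1})(y)\circ T\bigr).
\]
Choose finitely many $\theta$ for which the functionals $\cL_\theta(0)$ have
the same common kernel as the whole family, and let $\cL(y)$ be the linear
map with these components $\cL_\theta(y)$. By \eqref{eq:system} and the
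chain rule, $\cL(w)Dw=0$ almost everywhere.

On the space of homogeneous polynomial maps $v:E^*\to\R^d$ of degree $k$,
consider the linear map $\sigma(y):v\mapsto\cL(y)Dv$, whose values are
homogeneous polynomial maps of degree $k-1$. Lemma~\ref{lem:finite-type}
says that $\sigma(0)$ is injective. Shrink $O$ so that $\psi(O)$ is a ball
and $\sigma(y)$ is defined and injective on a neighborhood of its closure.
There it has the analytic left inverse $(\sigma^*\sigma)^{-1}\sigma^*$.
Taking $v(\lambda)=\ell(\lambda)^k\xi$ shows that
$\cL(y)(\ell\otimes\xi)\neq0$ for nonzero $\ell$ and $\xi$. Hence $w$ is
smooth by Lemma~\ref{lem:elliptic}.

Differentiate $\cL(w)Dw=0$ a total of $k-1$ times, and identify symmetric
multilinear maps with homogeneous polynomials. The part containing $D^kw$ is
a nonzero constant multiple of $\sigma(w)D^kw$. Every other term is
multilinear in some $D^{j_1}w,\dots,D^{j_s}w$ with $1\leq j_i<k$ and
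$j_1+\dots+j_s=k$, and has coefficients that are bounded analytic functions
of $w$. Applying the left inverse gives \eqref{eq:prolonged} and
\eqref{eq:weight}.
\end{proof}

Part (b) of the following lemma drives all the continuation arguments below.

\begin{lemma}\label{lem:extension}
\begin{enumerate}
\item[(a)] If $u$ is coherent and $M_\chi\circ u$ is locally Lipschitz for
every $\chi\in\cT$, then $u$ is analytic.
\item[(b)] For every $q\in\cN$ and $R>1$ there is a neighborhood $O'$ of $q$
such that every analytic coherent map $B(\lambda_0,r)\to O'$, for any
$\lambda_0$ and $r$, extends to an analytic coherent map
$B(\lambda_0,Rr)\to\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in a chart given by Lemma~\ref{lem:prolongation}.

\textbf{Step 1.} Recover a solution from its jet at one point.

By \eqref{eq:prolonged}, the jet $J=(w,Dw,\dots,D^{k-1}w)$ satisfies
$\partial_\mu J=\cF(J)\mu$ for all $\mu\in E^*$, where $\cF$ is analytic and
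independent of $w$. By \eqref{eq:weight}, $\cF(0)=0$. Let $\Gamma(J_0,\mu)$
be the value at time $1$ of the solution of the ordinary differential
equation $\gamma'=\cF(\gamma)\mu$ with $\gamma(0)=J_0$. The map $\Gamma$ is
analytic on its open domain, which contains all pairs $(J_0,0)$ and all
pairs $(0,\mu)$. By uniqueness,
\begin{equation}\label{eq:jet}
J(\lambda_0+\mu)=\Gamma(J(\lambda_0),\mu)\qquad\text{for small }\mu.
\end{equation}
This proves (a).

For (b), translate and dilate so that $\lambda_0=0$ and $r=2$. By
compactness, $\Gamma(J_0,\cdot)$ is defined on $B(0,2R)$ for all
sufficiently small $J_0$. If $J(0)$ is this small, then the first component
of $\Gamma(J(0),\cdot)$ extends $w$ to $B(0,2R)$, by \eqref{eq:jet} and the
identity theorem. The corresponding map into $\cN$ is coherent by
Lemma~\ref{lem:divergence}. It therefore suffices to carry out the next
step.

\textbf{Step 2.} Show that $J(0)$ is small if $w$ is uniformly small.

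Suppose that $|w|\leq\varepsilon$ on $B(0,2)$, and put
\[
\kappa(\lambda)=\max_{1\leq j<k}|D^jw(\lambda)|^{1/j},\qquad
\Lambda=\max_{|\lambda|\leq1}(1-|\lambda|)\kappa(\lambda).
\]
Let $0<\tau\leq1$ and assume that $\Lambda\geq2\tau$. Let the maximum be
attained at $\lambda_1$, and write $\rho=(1-|\lambda_1|)/2$ and
$\kappa_1=\kappa(\lambda_1)$, so that $\Lambda=2\rho\kappa_1$. On
$B(\lambda_1,\rho)$ we have $\kappa\leq\Lambda/\rho=2\kappa_1$, and hence
$|D^kw|\leq C(2\kappa_1)^k$. Put $s=\tau/\kappa_1\leq\rho$. The Taylor
polynomial of $w$ of degree $k-1$ at $\lambda_1$ is bounded on
$B(\lambda_1,s)$ by a constant times $\varepsilon+\tau^k$. All norms on
polynomials of degree less than $k$ are equivalent, so
\[
s^j|D^jw(\lambda_1)|\leq C_1(\varepsilon+\tau^k)\qquad(1\leq j<k),
\]
with $C_1$ independent of $w$, $\varepsilon$ and $\tau$. For the index $j$
that realizes $\kappa_1$, the left-hand side is $\tau^j\geq\tau^{k-1}$. This
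is impossible if $\tau\leq1/(2C_1)$ and $\varepsilon<\tau^{k-1}/(2C_1)$.
Under these conditions, therefore, $\kappa(0)\leq\Lambda<2\tau$. Choose
first $\tau$ and then $\varepsilon$ small enough, and take
$O'=\{|\psi|<\varepsilon\}$.
\end{proof}

\subsection{The obstruction to continuation}

For the rest of this section, let $V$, $\Phi$, $E$ and $p$ satisfy the
hypotheses of Theorem~\ref{thm:hyperplane}. Choose $\nu\in V\setminus E$ and
put
\[
\iota_\lambda(x)=x+\nu\lambda(x),\qquad H_\lambda=\iota_\lambda(E)
\qquad(\lambda\in E^*).
\]
The map $\lambda\mapsto H_\lambda$ is the standard chart on the set of
hyperplanes not containing $\nu$. By hypothesis there is $\delta>0$ such
that $u_\lambda=\Phi\circ\iota_\lambda$ belongs to $\cN$ for
$|\lambda|<\delta$. The map $u$ is continuous by Lemma~\ref{lem:limits}, and
it is plainly coherent. Its moments are Lipschitz in $\lambda$ because
$\Phi$ is Lipschitz. So $u$ is analytic by Lemma~\ref{lem:extension}(a).

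Call an open convex set $U\ni0$ \emph{admissible} if the germ of $u$ at $0$
extends to an analytic map $U\to\cN$. The extensions to two admissible sets
agree on their intersection, which is convex and contains $0$, so we denote
all of them by $u$. In particular, a union of admissible sets is admissible
if it is convex.

On an admissible set $U$ the map $u$ is coherent, by
Lemma~\ref{lem:divergence}. Hence the formula
\[
\Phi_U(\iota_\lambda(x))=u_\lambda(x)
\]
defines a positive function on
$\Omega_U=\{\iota_\lambda(x):x\neq0,\ \lambda\in U\}$. The map
$(x,\lambda)\mapsto\iota_\lambda(x)$ is a submersion where $x\neq0$, so
$\Omega_U$ is open and $\Phi_U$ is continuous. In general $\Phi_U$ differs
from $\Phi$. However, if $B(0,\delta)\subset U$, then
\begin{equation}\label{eq:agree}
\Phi_U(x+\nu t)=\Phi(x+\nu t)\qquad(x\in E,\ |t|<\delta|x|).
\end{equation}

\begin{lemma}\label{lem:boundary}
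Let $U$ be admissible, let $\lambda_*\in\partial U$ be a smooth point with
outer normal $a$, and put $z=\iota_{\lambda_*}(a)$. Then
$H_{\lambda_*}\setminus z\F\subset\Omega_U$. As $\lambda\to\lambda_*$ in
$U$, the gauges $u_\lambda$ converge locally uniformly to a function $q$,
and exactly one of the following holds.
\begin{enumerate}
\item[(a)] The function $q$ is positive away from $0$, and $u$ extends
analytically to the union of $U$ and a ball centered at $\lambda_*$.
\item[(b)] The function $q$ vanishes on $a\F$, and
\begin{equation}\label{eq:degenerate}
\Phi_U(v+zt)=\Phi_U(v)\qquad(v\in H_{\lambda_*}\setminus z\F,\ t\in\F).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in E\setminus a\F$. We claim that the affine subspace
$\{\lambda:\lambda(x)=\lambda_*(x)\}$ meets $U$. Otherwise, by the
Hahn--Banach theorem, it lies in the unique real supporting hyperplane at
$\lambda_*$. Then $\re\mu(a)=0$ whenever $\mu(x)=0$, which contradicts the
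independence of $x$ and $a$. Thus $\iota_{\lambda_*}(x)\in\Omega_U$, and
\[
u_\lambda(x)=\Phi_U(\iota_\lambda(x))\longrightarrow
\Phi_U(\iota_{\lambda_*}(x))>0\qquad(\lambda\to\lambda_*).
\]
By Lemma~\ref{lem:limits}, $u_\lambda$ converges locally uniformly to some
$q=p\circ g$, and $\ker g=\{q=0\}$ is a real subspace of $a\F$. It is an
$\F$-subspace because $q$ is a limit of gauges. So it equals $a\F$ or
$\{0\}$. If it equals $a\F$, then $q(x+at)=q(x)$ for all $x$ and $t$, which
gives \eqref{eq:degenerate}.

If $\ker g=\{0\}$, then $u_\lambda\to q$ in $\cN$. Choose $\rho>0$ with
$B(0,\rho)\subset U$, choose $R>|\lambda_*|/\rho$, and let $O'$ be given by
Lemma~\ref{lem:extension}(b). The balls $B(s\lambda_*,(1-s)\rho)$ lie in $U$
and shrink to $\lambda_*$ as $s\uparrow1$, so $u$ maps one of them into
$O'$. From that ball $u$ extends to $B'=B(s\lambda_*,R(1-s)\rho)$, which
contains $\lambda_*$. The extension agrees with $u$ on the convex set
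$U\cap B'$ by the identity theorem.
\end{proof}

We call the smooth point $\lambda_*$ \emph{regular} in case (a) and
\emph{degenerate} in case (b). The extensions at different regular points
are compatible. Indeed, if two open balls with centers in $\overline U$
meet, then their intersection meets the segment between the centers. Being
open, it meets $U$, and being convex, it is connected. Hence
\begin{equation}\label{eq:glue}
\text{$u$ extends analytically to an open set containing $U$ and all its
regular points.}
\end{equation}

The next proof is a sweeping argument of the kind used for Bochner's tube
theorem.

\begin{lemma}\label{lem:maximal}
There is a largest balanced admissible set $U_\nu$. If $\lambda$ is a smooth
point of $\partial U_\nu$, then $\omega\lambda$ is degenerate for some
$\omega\in\F$ with $|\omega|=1$.
\end{lemma}

\begin{proof}
Let $U_\nu$ be the union of all balanced admissible sets. For the first
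assertion we only need to show that $U_\nu$ is convex. Let $\lambda_1$ and
$\lambda_2$ belong to balanced admissible sets $U_1$ and $U_2$. For small
$\varepsilon>0$, the compact balanced convex sets
\[
C_i=\{t\lambda_i:t\in\F,\ |t|\leq1\}+\overline{B(0,\varepsilon)}
\]
satisfy $C_i\subset U_i$. For $0<s\leq1$ put $D_s=\conv(C_1\cup sC_2)$. Then
$D_s=C_1$ for small $s$, and
\begin{equation}\label{eq:nested}
(s/s')D_{s'}\subset D_s\subset D_{s'}\qquad(s\leq s').
\end{equation}
Let $\tau>0$ be the supremum of those $s$ for which $\Int D_s$ is
admissible. By \eqref{eq:nested}, the set
$\Int D_\tau=\bigcup_{s<\tau}\Int D_s$ is admissible.

The set $D_\tau$ is a union of closed balls of radius $\tau\varepsilon$, so
each $\lambda_*\in\partial D_\tau$ is smooth. Let $a$ be its outer normal.
The maximum $c$ of $\re\lambda(a)$ over $D_\tau$ is attained at $\lambda_*$,
and also at some $\mu\in C_1\cup\tau C_2\subset U_1\cup U_2$. Since $D_\tau$
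is balanced, $|\lambda(a)|\leq c$ on $D_\tau$, and therefore
$\lambda_*(a)=c=\mu(a)$. Coherence on $\Int D_\tau$ now gives
\[
u_{s\lambda_*}(a)=u_{s\mu}(a)\longrightarrow u_\mu(a)>0\qquad(s\uparrow1).
\]
Thus every point of $\partial D_\tau$ is regular. By \eqref{eq:glue}, $u$
extends to a neighborhood of the compact set $D_\tau$, and
\eqref{eq:nested} forces $\tau=1$. Hence
$[\lambda_1,\lambda_2]\subset\Int D_1\subset U_\nu$.

Now let $\lambda\in\partial U_\nu$ be smooth. All the points $\omega\lambda$
with $|\omega|=1$ are then smooth boundary points. Suppose that they are all
regular. By \eqref{eq:glue}, $u$ extends to a neighborhood of the compact
disc $\Delta=\{t\lambda:|t|\leq1\}$. For small $\varepsilon$ the set
$\Delta+B(0,\varepsilon)$ is then balanced and admissible, so
$\lambda\in U_\nu$. This is impossible because $U_\nu$ is open.
\end{proof}

Note that $B(0,\delta)\subset U_\nu$, so \eqref{eq:agree} applies to
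$U=U_\nu$.

\subsection{The globalization of the family}

For $e\in E$, write $e^\circ=\{\lambda\in E^*:\lambda(e)=0\}$. We first show
that for a well-chosen $\nu$ the continuation exists along a whole
hyperplane of $E^*$.

\begin{lemma}\label{lem:extreme}
There are $\nu\in V\setminus E$ and $e\in E\setminus\{0\}$ such that
$e^\circ\subset U_\nu$.
\end{lemma}

\begin{proof}
Let $e$ be an extreme point of $\{x\in E:p(x)\leq1\}$, and let
$Z(e)\subset V$ be the subspace from Lemma~\ref{lem:flat}. Extremality gives
$Z(e)\cap E=\{0\}$. We can therefore choose $\nu\in V\setminus E$ with
$Z(e)\subset\nu\F$. Write $U=U_\nu$.

Suppose that $e^\circ\not\subset U$. Then $e^\circ$ contains a point
$\lambda$ of $\partial U$. Choose smooth points $\lambda_j\to\lambda$ of
$\partial U$. Lemma~\ref{lem:maximal} gives degenerate points
$\mu_j=\omega_j\lambda_j$ with $|\omega_j|=1$. Let $a_j$ be the unit outer
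normal at $\mu_j$. After passing to a subsequence, $\mu_j\to\mu$ and
$a_j\to a$, where $\mu(e)=0$ and $|a|=1$. Since $B(0,\delta)\subset U$, we
have $\re\mu_j(a_j)\geq\delta$, and so $\mu(a)\neq0$. Thus $e$ and $a$ are
linearly independent, and so are $e$ and $a_j$ for large $j$.

Put $v_j=\iota_{\mu_j}(e)$ and $z_j=\iota_{\mu_j}(a_j)$. Then $v_j\to e$ and
$z_j\to z=a+\nu\mu(a)$. For large $j$, \eqref{eq:degenerate} gives
\[
\Phi_U(v_j+z_jt)=\Phi_U(v_j)\qquad(t\in\F).
\]
By \eqref{eq:agree}, $\Phi_U=\Phi$ near $e$. Passing to the limit, we obtain
$\Phi(e+zt)=\Phi(e)$ for all small $t$. Hence $z\in Z(e)\subset\nu\F$, which
contradicts $a\neq0$.
\end{proof}

\begin{lemma}\label{lem:slab}
Let $\nu\in V\setminus E$ and $e\in E\setminus\{0\}$ satisfy
$e^\circ\subset U_\nu$. Then either $U_\nu=E^*$, or \eqref{eq:cylinder}
holds for some $z\in V\setminus E$ and $\eta>0$.
\end{lemma}

\begin{proof}
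Write $U=U_\nu$ and assume that $U\neq E^*$. An open convex set containing a
subspace is invariant under translation by that subspace. As $U$ is also
balanced, we have $U=\{\lambda:|\lambda(e)|<r\}$ with $0<r<\infty$. Each
$\lambda\in\partial U$ is smooth, with outer normal in $e\F$. It is
degenerate exactly when $u_{s\lambda}(e)\to0$ as $s\uparrow1$, and by
coherence this condition depends only on $\lambda(e)$. By
Lemma~\ref{lem:maximal}, there is thus $c\in\F$ with $|c|=r$ such that every
$\lambda$ with $\lambda(e)=c$ is degenerate.

Put $z=e+\nu c\notin E$. For $x\in E\setminus e\F$, choose $\lambda$ with
$\lambda(e)=c$ and $\lambda(x)=0$. Then $x\in H_\lambda\setminus z\F$, and
\eqref{eq:degenerate} gives $\Phi_U(x+zt)=\Phi_U(x)$ for all $t$. If
$\eta>0$ is small enough, independently of $x$, then \eqref{eq:agree}
applies to $x+zt=(x+et)+\nu ct$ whenever $|t|\leq\eta\,\Phi(x)$. This proves
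\eqref{eq:cylinder} for $x\notin e\F$, and continuity gives it for all
$x\in E$.
\end{proof}

It remains to pass from one chart to all of them.

\begin{theorem}\label{thm:global}
Under the hypotheses of Theorem~\ref{thm:hyperplane}, suppose that
\eqref{eq:cylinder} fails for all $z\in V\setminus E$ and $\eta>0$. Then
there is a gauge $\Psi$ on $V$, equal to $\Phi$ on all hyperplanes close to
$E$, whose restriction to every hyperplane is equivalent to $p$. Moreover,
near each point of $\Gr_n(V)$ there is an analytic family of maps
$A_H\in\Hom_\R(E,V)$ with
\[
A_H(E)=H,\qquad\Psi\circ A_H=p.
\]
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:extreme} and~\ref{lem:slab}, there is $\nu$ with
$U_\nu=E^*$. Then $\Psi_0=\Phi_{U_\nu}$ is a positive continuous function on
$V\setminus\nu\F$. For $b\in E$, put $\nu_b=\nu-b$, and mark the objects
associated with $\nu_b$ by a superscript $b$.

Let $b\neq0$. If $|\lambda(b)|<1$, then $T_\lambda x=x-b\lambda(x)$ defines
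an invertible $\F$-linear map of $E$, and
$\iota^b_\lambda=\iota_{\lambda'}\circ T_\lambda$ with
$\lambda'=\lambda\circ T_\lambda^{-1}$. On $E\setminus\{0\}$ we therefore
have
\begin{equation}\label{eq:chart-change}
\Psi_0\circ\iota^b_\lambda=u_{\lambda'}\circ T_\lambda.
\end{equation}
The right-hand side is an analytic map from $\{|\lambda(b)|<1\}$ to $\cN$,
and it equals $u^b_\lambda$ for small $\lambda$. Hence this balanced convex
set is admissible for $\nu_b$. It contains $b^\circ$, so $U_{\nu_b}=E^*$ by
Lemma~\ref{lem:slab}. We obtain a positive continuous function $\Psi_b$ on
$V\setminus\nu_b\F$ with $\Psi_b\circ\iota^b_\lambda=u^b_\lambda$ on
$E\setminus\{0\}$ for all $\lambda\in E^*$.

The hyperplanes $H^b_\lambda$ with $\lambda(b)=0$ cover the complement of
$b\F+\nu\F$. By \eqref{eq:chart-change}, $\Psi_b=\Psi_0$ on this complement,
which is open and dense because $\dim V\geq3$. By continuity, any two of the
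functions $\Psi_b$, $b\in E$, agree on their common domain. Together they
define a function $\Psi$ on $V\setminus\{0\}$, and we set $\Psi(0)=0$.

The vectors $\nu_b$ span $V$, so every hyperplane is of the form
$H^b_\lambda$. The restriction of $\Psi$ to it is a gauge equivalent to $p$.
Any two vectors lie in a common hyperplane, so $\Psi$ is a gauge on $V$. It
agrees with $\Phi$ on $H_\lambda$ for $|\lambda|<\delta$. Finally, we can
write $u^b_\lambda=p\circ g_\lambda$ locally, with $g_\lambda\in\GL_\R(E)$
analytic in $\lambda$. The maps $\iota^b_\lambda\circ g_\lambda^{-1}$ form
the required family.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

The gauge $\Psi$ satisfies the global hypothesis of Banach's question, so
the following lemma is not new. Case~1 of its proof is the argument of Lu
and Yang~\cite{LY}, in the generality observed in~\cite{AK,Dai}, and Case~2
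is due to Gromov~\cite{Gromov}. We include the proof because the analytic
families of Theorem~\ref{thm:global} make it short.

\begin{lemma}\label{lem:quadratic}
In the situation of Theorem~\ref{thm:global}, $p^2$ is a real quadratic
form.
\end{lemma}

\begin{proof}
Fix a Hermitian inner product on $V$, let $m=\dim_\R V$, and let
$\Sph^{m-1}$ be the unit sphere. By Theorem~\ref{thm:global},
\[
\cP=\{(\xi,A)\in\Sph^{m-1}\times\Hom_\R(E,V):A(E)=\xi^\perp,\
\Psi\circ A=p\}
\]
is a smooth submanifold and a principal $G$-bundle over $\Sph^{m-1}$. The
homotopy groups of a compact Lie group in positive even degrees are finite
\cite[Chapter~V]{Serre}. By the exact sequence of the bundle, for odd
$j\geq3$ every element of $\pi_j(\Sph^{m-1})$ has a positive multiple that
lifts to $\pi_j(\cP)$.

\textbf{Case 1.} The number $m$ is even.

Then $m\geq4$. Taking $j=m-1$, we get a smooth map
$\xi\mapsto(\phi(\xi),A_\xi)$ from $\Sph^{m-1}$ to $\cP$ with
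$\deg\phi\neq0$. Extend $A$ to a smooth map $V\to\Hom_\R(E,V)$. For
$y\in E\setminus\{0\}$ put $F_y(x)=A_xy$, and let $K=\{\Psi\leq1\}$. On
$\Sph^{m-1}$, the map $F_y$ takes values in $p(y)\partial K$ and is
orthogonal to $\phi$, so it is homotopic to $\phi$ in $V\setminus\{0\}$. Its
Brouwer degree on the unit ball is therefore $\deg\phi$ at interior points
of $p(y)K$, and zero outside $p(y)K$. For $l=0,1$, the change of variables
formula with degree \cite[Theorem~5.27]{FG} gives
\[
\int_{|x|<1}|F_y(x)|^{2l}\det DF_y(x)\dd x
=\deg\phi\cdot p(y)^{m+2l}\int_K|v|^{2l}\dd v.
\]
The left-hand side is a homogeneous polynomial in $y$. Thus $P_0=p^m$ and
$P_1=p^{m+2}$ are polynomials, and $P_1^{m/2}=P_0^{m/2+1}$. By unique
factorization $P_0$ divides $P_1$, so $p^2=P_1/P_0$ is a quadratic form.

\textbf{Case 2.} The number $m$ is odd.

Then $\F=\R$ and $n=m-1$ is even. The group $\pi_{2n-1}(\Sph^n)$ has an
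element of infinite order, so there is a map $f:\Sph^{2n-1}\to\cP$ whose
projection to $\Sph^n$ has infinite order. Let $W$ be the unit tangent
bundle of $\Sph^n$. For $y\neq0$ define $e_y:\cP\to W$ by
$e_y(\xi,A)=(\xi,Ay/|Ay|)$. Then $e_y\circ f$ has infinite order in
$\pi_{2n-1}(W)$. The closed $(2n-1)$-manifold $W$ is $\R P^3$ if $n=2$, and
is a simply connected rational homology sphere if $n\geq4$. In both cases
the Hurewicz map in degree $2n-1$ has finite kernel~\cite{Serre}. Hence
$e_y\circ f$ has nonzero degree, and $e_y$ is surjective. Looking at one
fiber, we see that the orbit $Gy$ meets every ray of $E$. Thus $G$ is
transitive on $\{p=1\}$. The compact group $G$ preserves a Euclidean norm,
and $p$ must be a multiple of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyperplane}]
If there are no $z$ and $\eta$ satisfying \eqref{eq:cylinder}, then
Theorem~\ref{thm:global} and Lemma~\ref{lem:quadratic} show that $p^2$ is
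quadratic.
\end{proof}

Two patching lemmas take us from hyperplanes to arbitrary codimension; for
finite-dimensional real spaces, compare~\cite{IMN2}. In both lemmas, $X$ is
a normed space over $\F$, $\Phi$ is a continuous gauge on $X$,
$2\leq n<\dim X$, and $\cU\subset\Gr_n(X)$ is a nonempty connected open set
such that the gauges $\Phi|_H$, $H\in\cU$, are mutually equivalent. Then
$\Phi^2$ is a real quadratic form either on every member of $\cU$ or on
none.

\begin{lemma}\label{lem:patch-quadratic}
If $\Phi^2$ is quadratic on the members of $\cU$, then there is a bounded
positive semidefinite Hermitian form $h$ on $X$ with $\Phi(x)^2=h(x,x)$ on
the open set $\Omega=\bigcup_{H\in\cU}(H\setminus\{0\})$.
\end{lemma}

\begin{proof}
Let $0\neq x\in H\in\cU$, and complete $x$ to a basis $x,v,x_3,\dots,x_n$ of
$H$. There are open balls $B\ni x$ and $B'\ni v$ in $X$ such that
$x',v',x_3,\dots,x_n$ span a member of $\cU$ for all $x'\in B$ and
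$v'\in B'$. In particular $B\subset\Omega$, and $\Phi^2$ is a polynomial of
degree at most two on each line $x'+\R v'$.

Let $W$ be a finite-dimensional real subspace containing $x$ and $v$. On
$W\cap B$ we have $\partial_{v'}^3\Phi^2=0$, in the sense of distributions,
for an open set of vectors $v'\in W$. By polarization all third derivatives
vanish there. Being homogeneous, $\Phi^2$ therefore agrees on $W\cap B$ with
a unique quadratic form on $W$. As $W$ varies these forms are compatible, so
they define a real quadratic form $Q_x$ on $X$ with $Q_x=\Phi^2$ on $B$. For
small $y$,
\[
2Q_x(y)=\Phi(x+y)^2+\Phi(x-y)^2-2\Phi(x)^2.
\]
Hence $Q_x$ is bounded, and it is nonnegative because $\Phi^2$ is convex.

A quadratic form is determined by its values on any ball, so $x\mapsto Q_x$
is locally constant on $\Omega$. It is thus constant on each connected set
$H\setminus\{0\}$, and its value there is a locally constant function of
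$H\in\cU$. So $Q_x=Q$ does not depend on $x$. If $\F\neq\R$ and
$|\omega|=1$, then $Q(x\omega)=Q(x)$ on $\Omega$, and hence on $X$.
Polarization now gives the Hermitian form $h$.
\end{proof}

\begin{lemma}\label{lem:patch-cylinder}
If $\Phi^2$ is not quadratic on the members of $\cU$, then there is a closed
subspace $Y\subset X$ such that, for every $H\in\cU$,
\[
X=H\oplus Y\qquad\text{and}\qquad
\Phi(x)=\min_{y\in Y}\Phi(x+y)\quad(x\in H).
\]
Moreover, $Y\subset Z(x)$ whenever $0\neq x\in H\in\cU$.
\end{lemma}

\begin{proof}
For $H\in\cU$, let $Y_H$ be the set of those $z\in X$ for which there is
$\eta>0$ such that $\Phi(x+zt)=\Phi(x)$ for all $x\in H$ and
$|t|\leq\eta\,\Phi(x)$. It is a subspace by Lemma~\ref{lem:flat}. Taking
$x=z$ shows that $Y_H\cap H=\{0\}$. For every $v\notin H$,
Theorem~\ref{thm:hyperplane} applied in $H+v\F$ gives a vector of
$Y_H\cap(H+v\F)$ outside $H$. Hence $X=H\oplus Y_H$.

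By definition, $Y_H\subset Z(x)$ for $0\neq x\in H$. So Lemma~\ref{lem:flat}
gives $\Phi(x+y)\geq\Phi(x)$ for $x\in H$ and $y\in Y_H$. In particular, the
projection onto $H$ along $Y_H$ is bounded, and $Y_H$ is closed. Since $\cU$
is connected, it remains to show that $H\mapsto Y_H$ is locally constant.

Let $W\supset H$ be a finite-dimensional subspace. Applying
Lemma~\ref{lem:flat} to a basis of $Y_H\cap W$, we find $\eta>0$ with
\[
\Phi(x+y)=\Phi(x)\qquad(x\in H,\ y\in Y_H\cap W,\ \|y\|\leq\eta\,\Phi(x)).
\]
Every $H'\in\Gr_n(W)$ close to $H$ consists of vectors $x+y$ of this kind
with $\|y\|\leq\eta\,\Phi(x)/2$. Therefore $Y_H\cap W\subset Y_{H'}\cap W$,
and the two spaces are equal because they have the same dimension. Thus
$H\mapsto Y_H\cap W$ is locally constant on $\cU\cap\Gr_n(W)$.

Finally, let $H'\in\Gr_n(X)$ be close to $H$. Linear interpolation between
nearby bases joins $H$ to $H'$ by a path in $\cU\cap\Gr_n(H+H')$. So
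$Y_H\cap W=Y_{H'}\cap W$ for every finite-dimensional $W\supset H+H'$, which
means that $Y_H=Y_{H'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under (i), every member of $\cU$ is an $n$-dimensional Hilbert space. Under
(ii), every member is isometric to $X/Y$. Conversely, suppose that the
members of $\cU$ are mutually isometric. By the Mazur--Ulam theorem they are
real-linearly isometric, so the preceding lemmas apply to $\Phi=\|\cdot\|$.
Lemma~\ref{lem:patch-quadratic} gives (i), and
Lemma~\ref{lem:patch-cylinder} gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $\Phi$ be the Minkowski functional of $K$. In the case of
Lemma~\ref{lem:patch-quadratic}, take $Q(x)=h(x,x)$. In the case of
Lemma~\ref{lem:patch-cylinder}, the projection along $Y$ maps $K$ onto
$K\cap H$ for every $H\in\cU$. Hence $K'=K+Y$ satisfies $K'=(K\cap H)+Y$ and
$K'\cap H=K\cap H$ for every $H\in\cU$.
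\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strict}]
We may shrink the open set so that it is connected. In the case of
Lemma~\ref{lem:patch-cylinder}, the norm is constant on a segment of a real
line that misses the origin. Strict convexity forbids this. So does
analyticity, since the norm would then be constant on the whole line. Hence
Lemma~\ref{lem:patch-quadratic} applies, and the subspaces are Hilbert
spaces. If the norm is analytic, the identity $\|x\|^2=h(x,x)$ extends from
$\Omega$ to the connected set $X\setminus\{0\}$.
\end{proof}

\begin{remark}
Convexity of the individual sections would not suffice for
Theorem~\ref{thm:global}. Convexity of the ambient gauge enters in
Lemma~\ref{lem:extreme}, through the fact that $Z(e)$ is a subspace. To see
that it is needed, consider the function $(|x|^2-|t|^2)^{1/2}$ of $x+\nu t$
near $E$. It gives the coherent family
$u_\lambda(x)=(|x|^2-|\lambda(x)|^2)^{1/2}$ of Euclidean norms, which is not
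cylindrical. This family exists on the open unit ball of $E^*$ and
degenerates at every boundary point.
\end{remark}

\end{document}
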